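\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Cu}{{\mathcal C}}
\newcommand{\Ri}{{\mathcal R}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\gb}{{\mathbf g}}
\newcommand{\mb}{{\mathbf m}}
\newcommand{\nb}{{\mathbf n}}
\newcommand{\xb}{{\mathbf x}}
\newcommand{\yb}{{\mathbf y}}
\newcommand{\zb}{{\mathbf z}}
\newcommand{\Xb}{{\mathbf X}}
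\newcommand{\Yb}{{\mathbf Y}}
\newcommand{\Zb}{{\mathbf Z}}
\numberwithin{equation}{section}

\title{Bounded Height in Pencils of Division Groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Amoroso, Masser and Zannier proved that, when a finitely generated subgroup and a subvariety of a torus move in a pencil, new intersections occur only at parameters of bounded height. They later observed that this can fail for groups of finite rank, and treated some particular equations. We prove the general theorem for finite rank: at a parameter $P$ of large height, every intersection becomes an identical relation once a factor of degree $O(1/h(P))$ is replaced by its value at $P$. As a consequence we get a height bound of optimal order for the zeros of power sums with an arbitrary rational exponent.

The proof is effective. It rests on an estimate which is uniform in the pencil: the constants depend only on dimensions and degrees, and the heights of the data enter linearly.
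\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\F$ is the function field of a smooth projective curve $\Cu$ over $\Qb$. We fix a non-constant $t\in\F$ and measure points $P\in\Cu(\Qb)$ by the Weil height $h(P)=h(t(P))$. A subvariety $V$ of $\Gm^r$ over $\F$, possibly reducible, comes with a finite system of equations, whose specializations define the fibre $V_P$. A subgroup of $\Gm^r(\F)$ is {\it constant-free} if no character of $\Gm^r$ takes on it a constant value other than a root of unity. Extending a theorem of Bombieri, Masser and Zannier~\cite{BMZ}, in which $V$ is the origin, Amoroso, Masser and Zannier obtained the following.

\begin{theorem}[\cite{AMZ1}, Theorem 1.2]
\label{AMZ}
Let $\Gamma_0\subset\Gm^r(\F)$ be finitely generated and constant-free, and let $V\subseteq\Gm^r$ be a subvariety over $\F$. If $h(P)$ is large enough, then every $\gamma\in\Gamma_0$ with $\gamma(P)\in V_P$ lies in $V$.
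\end{theorem}

The model case is the equation $t^n+(1-t)^n=1$ of Beukers~\cite{Be}.

The Mordell-Lang Theorem, which Theorem~\ref{AMZ} complements, holds for groups of finite rank. So one would like to allow rational exponents. The literal extension is false: the equation $t^\lambda=2t$ has a solution of height $(\log2)/|\lambda-1|$. The problem was taken up in~\cite{AMZ2}, where two obstacles are identified, namely such failures near special exponents and the control of vanishing subsums. They are overcome there for certain particular equations. We consider the general

\medskip
\noindent{\bf Question}: {\it For a group of finite rank and an arbitrary $V$, what are the intersections at parameters of large height?}
\medskip

Let $\Gamma\subset\Gm^r(\Fb)$ be the division group of $\Gamma_0$, that is, the set of points with a positive power in $\Gamma_0$. After a finite extension of $\F$, any group of finite rank lies in the division group of one of its finitely generated subgroups over $\F$. We extend each place $P$ to $\Fb$ in any way; no constant will depend on the choice. For $f\in\Fb^*$ let $\deg f$ be its degree in a finite extension $\F'$ containing it, divided by $[\F':\F]$. The degree of a point of $\Gm^r(\Fb)$ is the largest degree of its coordinates. For $\gamma\in\Gamma$ it is comparable with the size of the rational exponents which express $\gamma$ in a basis of $\Gamma_0$ modulo torsion. Our answer is as follows.

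\begin{theorem}
\label{specialization}
Let $\Gamma_0$ and $V$ be as in Theorem~\ref{AMZ}, and let $\Gamma$ be the division group of $\Gamma_0$. One can effectively find a real number $C$ and finitely many pairs $(\rho,B)$, with $\rho\in\Gamma$ and $B$ a subtorus of $\Gm^r$, having the following property. Let $h(P)\geq C$ and $\gamma\in\Gamma$. Then $\gamma(P)\in V_P$ if and only if, for one of these pairs and for some $\delta\in\Gamma$,
\begin{equation}
\label{structure}
\gamma\in\delta\rho B,\qquad \delta(P)\rho B\subseteq V,\qquad \deg\delta\leq\frac{C}{h(P)},\qquad h(\delta(P))\leq C.
\end{equation}
\end{theorem}

Thus $\gamma$ falls into $V$ as soon as its small factor $\delta$ is replaced by the constant $\delta(P)$. In the example above, $\rho=t$, $\delta=t^{\lambda-1}$ and $\delta(P)=2$. The theorem says that bounded height can fail in no other way.

Put $\dist(\gamma,V)=\inf\{\deg(\gamma/v):v\in V(\Fb)\}$.

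\begin{corollary}
\label{bounds}
There is an effective $C$, depending only on $\Gamma_0$, $V$ and $t$, such that if $\gamma\in\Gamma\setminus V$ and $\gamma(P)\in V_P$ then
$$
h(P)\leq C\max\Big(1,\frac1{\dist(\gamma,V)}\Big)\qquad\hbox{and}\qquad h(P)\leq CN,
$$
where $N$ is any positive integer such that $\gamma^N$ lies in $\Gamma_0$ up to torsion.
\end{corollary}

Both bounds are optimal up to the value of $C$, and the case $N=1$ contains Theorem~\ref{AMZ}.

For power sums the special exponents can be named. Let $f_1,\ldots,f_r\in\F^*$, with some ratio $f_i/f_j$ non-constant. Let $\Lambda$ be the set of $\lambda\in\Q$ for which $f_1^\lambda,\ldots,f_r^\lambda$ satisfy a linear relation over $\Qb$ without proper vanishing subsums. This set does not depend on the determinations of the powers, and it contains $0$.

\begin{theorem}
\label{powersums}
The set $\Lambda$ is finite, and there is an effective $C$, depending only on $f_1,\ldots,f_r$ and $t$, with the following property. Let $\lambda\in\Q\setminus\Lambda$ and $\alpha=(\alpha_1:\cdots:\alpha_r)\in{\mathbb P}^{r-1}(\Qb)$. If, for some determinations,
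\begin{equation}
\label{sum}
\alpha_1f_1(P)^\lambda+\cdots+\alpha_rf_r(P)^\lambda=0
\end{equation}
without proper vanishing subsums, then
$$
h(P)\leq C\Big(1+\frac{1+h(\alpha)}{\dist(\lambda,\Lambda)}\Big).
$$
\end{theorem}

For large integers $\lambda$ this is \cite[Theorem 1.4]{AMZ1}, where the coefficient of $h(\alpha)/\lambda$ is moreover explicit. We do not compute our constants.

Both theorems come from a statement in which the pencil itself may vary. Let $g_1,\ldots,g_s\in\F^*$ be multiplicatively independent modulo constants, and let $U\subset\Fb^*$ be the division group of $\langle g_1,\ldots,g_s\rangle$. Up to a root of unity, each $u\in U$ is $g_1^{\lambda_1}\cdots g_s^{\lambda_s}$ for a unique {\it exponent vector} in $\Q^s$. We put $\|u\|=\max|\lambda_i|$, and for tuples we take the maximum. The height of a polynomial is the projective height of its vector of coefficients. Let $G_i\in\Qb[T,Y]$ be irreducible with $G_i(t,g_i)=0$, and put
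$$
H_0=1+\max_i h(G_i).
$$

\begin{theorem}
\label{main}
For positive integers $r,s,d$ there is an effective $C=C(r,s,d)$ with the following property. Suppose that $t,g_1,\ldots,g_s$ have degree at most $d$. Let $V\subseteq\Gm^r$ be defined by equations $\Phi(t,\gb,\Xb)=0$, where the $\Phi$ are polynomials over $\Qb$ of degree at most $d$ and height at most $H$, with $H\geq H_0$. Let $h(P)\geq CH_0$, and let $\gamma\in U^r$ satisfy $\gamma(P)\in V_P$.

Then there are a basis $\chi_1,\ldots,\chi_r$ of the characters of $\Gm^r$ with exponents bounded by $C$, integers $0\leq k\leq r$ and $1\leq q\leq C$, and $\rho_1,\ldots,\rho_k\in U$ with $\|\rho_i\|\leq C$ and $\rho_i^q\in\langle g_1,\ldots,g_s\rangle$, such that, on putting $\delta_i=\chi_i(\gamma)/\rho_i$:
\begin{itemize}
\item[(a)] $\|\delta_i\|\leq CH/h(P)$ for $i\leq k$;
\item[(b)] $V_P$ contains the coset $\chi_i(\Xb)=\chi_i(\gamma(P))$, $i\leq k$;
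\item[(c)] if $h(P)\geq CH$, then $V$ contains the coset $\chi_i(\Xb)=\delta_i(P)\rho_i$, $i\leq k$.
\end{itemize}
\end{theorem}

The uniformity seems to be new even for integer exponents. In~\cite{AMZ1}, and in the recent variant \cite[Theorem 1.5]{AMZ3}, the constants depend on the pencil in an unspecified way.

We turn to the method. The argument of~\cite{AMZ1} uses Pad\'e-type approximations on $\Cu$, which require large exponents. We work instead on a hypersurface of $\Cu\times\Gm^r$. As in Habegger's work on the Bounded Height Conjecture~\cite{Ha1,Ha2}, an auxiliary function is obtained from a lower bound for the degree of a monomial map. The two factors receive different weights, as in the method of Vojta~\cite{Vo} in the forms given to it by Bombieri~\cite{Bo} and R\'emond~\cite{Re}. That method was applied to multiples of points on curves by Bays and Habegger~\cite{BH} and by Barroero, Dill and K\"uhne~\cite{BDK}. Our zero estimate is an elementary relative of Roth's Lemma and of Faltings's Product Theorem~\cite{Fa}; the device of intersecting an irreducible factor with its derivative is familiar from Dyson's Lemma (see~\cite{Vi}). These tools turn one polynomial relation among the $\gamma_j(P)$ into another with fewer variables, at a cost which does not depend on the denominators of the exponents. An induction then deals with large, small and intermediate exponents. The results of~\cite{AMZ1,AMZ2,AMZ3} are not used.

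\subsection{\tt Plan of the paper}
Section~\ref{app} contains examples and comments on sharpness. Section~\ref{auxi} collects estimates for algebraic functions and the zero estimate. In Section~\ref{strategy} we state the elimination of a variable as a Claim and deduce Theorem~\ref{main} from it. The Claim is proved in Section~\ref{proofclaim}. Section~\ref{coro} derives the other results stated above.

\section{Applications and further remarks}
\label{app}

\subsection{\tt Two examples}

{\it Example 1: Four powers}. Take $t,1-t,1+t,1$ for the $f_i$. By looking at $t=0$ we see that every $\lambda\in\Lambda$ is a non-negative integer, and the coefficients of $t$ and $t^2$ exclude $\lambda\geq3$. So the solutions of
$$
\alpha_1t^\lambda+\alpha_2(1-t)^\lambda+\alpha_3(1+t)^\lambda+\alpha_4=0
$$
without proper vanishing subsums satisfy, with an absolute effective $C$,
$$
h(t)\leq C\Big(1+\frac{1+h(\alpha)}{\min(|\lambda|,|\lambda-1|,|\lambda-2|)}\Big).
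$$

\medskip
{\it Example 2: Moving pencils}. Let $a_1,\ldots,a_s$ be distinct algebraic numbers, let $\alpha_i\in\Qb$ and let $n_{ij}\in\Z$. {\it If the rational function
$$
\sum_{i=1}^r\alpha_i\prod_{j=1}^s(t-a_j)^{n_{ij}}
$$
is not identically zero, its zeros have height at most $C(r,s)(1+h(\alpha)+\max h(a_j))$.}

Indeed, apply Theorem~\ref{main} with $g_j=t-a_j$ and $H=1+h(\alpha)+\max h(a_j)$. The numbers $\|\delta_i\|$ lie in $q^{-1}\Z$. If $h(P)/H$ is large, they vanish by (a). Then $\delta_i=\delta_i(P)$, and (c) shows that the function is zero.

\subsection{\tt Sharpness}
For $V=\{2\}$ and $\gamma=t^{1/N}$ on the projective line we have $\dist(\gamma,V)=1/N$, and $t=2^N$ is a solution. So the bounds of Corollary~\ref{bounds} and the bound for $\deg\delta$ in~\eqref{structure} have the right order.

Theorem~\ref{powersums} has the right order for {\it every} $\lambda\notin\Lambda$. Let $\lambda_0\in\Lambda$ be nearest to $\lambda$, with relation $\sum\beta_if_i^{\lambda_0}=0$. For $P$ of large height, the coefficients $\alpha_i=\beta_if_i(P)^{\lambda_0-\lambda}$ satisfy~\eqref{sum}, and $h(\alpha)=O(1+|\lambda-\lambda_0|h(P))$.

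Theorem~\ref{specialization} holds for all $V$ only if $\Gamma_0$ is constant-free. For suppose $\chi(\gamma)=c$ is a constant of infinite order. Choose $w\in\F^*$ outside $\Qb^*\chi(\Gamma)$, define $V$ by $\chi(\Xb)=w$, and solve $w(P)=c^n$. Theorem~\ref{main} does allow arbitrary constant factors, since they can be absorbed into $V$ at the price of their height.

\subsection{\tt A relation with Unlikely Intersections}
One may ask for which $V$ the literal extension of Theorem~\ref{AMZ} is true. Theorem~\ref{specialization} reduces this to the Zilber-Pink statement for tori over $\Qb$:

\smallskip
\noindent(ZP) {\it If an irreducible subvariety $W$ of a torus lies in no proper algebraic subgroup, then its points lying in algebraic subgroups of codimension $>\dim W$ are not Zariski dense in $W$.}
\smallskip

For curves this is a theorem of Maurin~\cite{Ma}. Proofs in general have just been announced (see the introduction of~\cite{DO}). We treat (ZP) as a hypothesis, and use it only in the next proposition.

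\begin{proposition}
\label{criterion}
Let $\Gamma=U^r$, and consider the following assertions.
\begin{itemize}
\item[(i)] The points $P$ with $\gamma(P)\in V_P$ for some $\gamma\in\Gamma\setminus V$ have unbounded height.
\item[(ii)] There are $\rho\in\Gamma$, a subtorus $B$ and an irreducible hypersurface $Z$ of $B$ over $\Qb$, not a torsion coset, with $\rho Z\subseteq V$ and $\rho B\not\subseteq V$.
\end{itemize}
Then {\rm(ii)} implies {\rm(i)}. The converse holds if $r\leq2$, and for all $r$ under {\rm(ZP)}.
\end{proposition}

\begin{proof}
Assume (ii). Choose a one-dimensional subtorus $S=\{\tau^{\mb}\}$ of $B$ which separates the monomials of an equation of $Z$, and also those of a non-zero equation of $B\cap\rho^{-1}V$. Each coset of $S$ in $B$ meets $Z$ in a finite non-empty set, and meets $\rho^{-1}V$ in a finite set. So the torsion cosets of $S$ cut out a dense subset of $Z$. The torsion points are not dense in $Z$, by Laurent's theorem~\cite{La}. Hence $\zeta\tau^{\mb}\in Z$ for a torsion point $\zeta\in B$ and some $\tau\in\Qb^*$ of infinite order. Choose $P_N$ with $g_1(P_N)=\tau^N$, and an $N$-th root $u_N$ of $g_1$ with $u_N(P_N)=\tau$. For large $N$ the point $\rho\zeta u_N^{\mb}$ is not in $V$, but specializes into $V_{P_N}$. This gives (i).

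Assume (i). By Theorem~\ref{specialization} we have sequences $P_i$, $\gamma_i\notin V$, $\delta_i$ satisfying~\eqref{structure} with one pair $(\rho,B_0)$ and with $h(P_i)\to\infty$. Let $\pi$ be the quotient map by $B_0$, and put $z_i=\pi\delta_i(P_i)$. Let $Z'$ be a minimal closed set containing $z_i$ for infinitely many $i$, and discard the other indices. Then $Z'$ is irreducible. After moving a torsion point from $\delta_i$ to $\rho$, the smallest torsion coset containing $Z'$ is a subtorus $B'$. Specialization is injective on $U$ at points of large height (\cite{BMZ}, or Theorem~\ref{AMZ} with $V=\{1\}$), so $\pi\delta_i\in B'$ for large $i$. Put $Z=\pi^{-1}Z'$ and $B=\pi^{-1}B'$. Then $\rho Z\subseteq V$ and $\gamma_i\in\rho B\setminus V$. Thus $Z\neq B$, and $Z$ is not a torsion coset.

Let $W\subseteq\Gm^s\times B'$ be the product of $Z'$ with the curve parametrized by $\gb$. It lies in no proper algebraic subgroup. The points $(\gb(P_i),z_i)$ are dense in $W$: otherwise, for large $i$, $g_1(P_i)$ would be a root of a non-zero polynomial with coefficients fixed polynomials in $z_i$, whereas $h(z_i)$ is bounded. These points lie in algebraic subgroups of dimension at most $s$. So (ZP) gives $\dim B'\leq\dim Z'+1$, which is (ii). If $r\leq2$, this inequality can fail only when $Z'$ is a point, and then $W$ is a curve.
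\end{proof}

\section{Notation and Auxiliary Results.}
\label{auxi}

All constants implied by $\ll$ and $O(\cdot)$ are effective. For a vector of integers, $|\cdot|$ is the maximum norm. Sums over the places $v$ of a number field carry the usual weights, and $|F|_v$ is the largest absolute value of a coefficient of $F$. We use three standard facts (see \cite[\S\S1.6, 2.9]{BG}).
\begin{itemize}
\item A root of a non-zero $F\in\Qb[T]$ has height at most $h(F)+\log2$.
\item (Gelfond.) If $F=F_1\cdots F_n\neq0$, then $\sum h(F_i)\leq h(F)+\sum_j\deg_{Z_j}F$, where the $Z_j$ are the variables.
\item (Siegel.) Consider at most $n/2$ homogeneous linear equations in $n$ unknowns over a number field, whose matrix has projective height at most $S$. They have a non-zero solution in that field of height at most $S+\log n+c$, where $c$ depends only on the field.
\end{itemize}

\subsection{Algebraic functions}
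In the next two lemmas $\Zb=(Z_1,\ldots,Z_k)$, and the constants depend only on $k,n,d$.

\begin{lemma}
\label{norm}
Let $y_1,\ldots,y_n$ lie in an integral domain containing $\Qb[\Zb]$, and suppose $A_i(\Zb,y_i)=0$ for non-zero polynomials $A_i$ of degree at most $d$. Given positive integers $N_j,D_i$, consider the $\Phi\in\Qb[\Zb,\Yb]$ with $\deg_{Z_j}\Phi\leq N_j$ and $\deg_{Y_i}\Phi\leq D_i$. Put
$$
N_j'=N_j+\sum_iD_i\deg_{Z_j}A_i,\qquad S=\sum_jN_j+\sum_iD_i(1+h(A_i)).
$$
\begin{itemize}
\item[(i)] There is a system of $O(N_1'\cdots N_k')$ homogeneous linear equations in the coefficients of $\Phi$, with matrix of height $O(S)$, which implies $\Phi(\Zb,\yb)=0$.
\item[(ii)] If $\Phi(\Zb,\yb)\neq0$, then it divides, in $\Qb[\Zb,\yb]$, a non-zero $F\in\Qb[\Zb]$ with $\deg_{Z_j}F\ll N_j'$ and $h(F)\ll h(\Phi)+S$.
\end{itemize}
\end{lemma}

\begin{proof}
The $\Qb(\Zb)$-algebra $\Qb(\Zb)[\Yb]/(A_1(\Zb,Y_1),\ldots,A_n(\Zb,Y_n))$ has its usual basis of at most $d^n$ monomials. Let $\ell_i$ be the leading coefficient of $A_i$ in $Y_i$. Multiplication by $\ell_iY_i$ has a matrix $M_i$ whose non-zero entries are, up to sign, coefficients of $A_i$ with respect to $Y_i$. Put $\Delta=\prod\ell_i^{D_i}$. For a monomial $\Zb^{\mathbf a}\Yb^{\mathbf b}$ in the given range, multiplication by $\Delta\Zb^{\mathbf a}\Yb^{\mathbf b}$ has matrix $\Zb^{\mathbf a}\prod\ell_i^{D_i-b_i}M_i^{b_i}$. Its entries have degree at most $N_j'$ in $Z_j$. Their coefficients are bounded at $v$ by $\prod(c_v|A_i|_v)^{D_i}$, with $c_v=1$ at finite places and $c_v\ll1$ at infinite ones. For (i), we ask that the matrix $M$ of $\Delta\Phi$ be zero.

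For (ii), write the characteristic polynomial of $M$ as $Y^a(F+YR(Y))$, with $0\neq F\in\Qb[\Zb]$ and $R\in\Qb[\Zb,Y]$. It vanishes at $b=\Delta\Phi(\Zb,\yb)\neq0$, so $F=-bR(b)$. The bounds hold because $F$ is a form of bounded degree, with bounded integer coefficients, in the entries of $M$.
\end{proof}

Given a place $v$ and positive radii $R_1,\ldots,R_k$, the {\it norm} of a formal series $\sum c_{\mathbf a}(\Zb-\zb)^{\mathbf a}$ is the sum of the numbers $|c_{\mathbf a}|_vR_1^{a_1}\cdots R_k^{a_k}$ if $v$ is infinite, and their supremum if $v$ is finite. It is submultiplicative. We need the following form of Eisenstein's theorem.

\begin{lemma}
\label{eisenstein}
Let $A(\Zb,Y)$ have degree at most $d$, and let $(\zb,y)$ be a zero with $y\neq0$ and $\partial_YA(\zb,y)\neq0$, all over a number field. Let $\xi$ be the series in $\Zb-\zb$ with constant term $y$ and $A(\Zb,\xi)=0$. There are $R_v\in(0,1]$, almost all equal to $1$, with
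$$
\sum_v\log(1/R_v)\ll1+h(A)+h(y)+\sum_jh(z_j),
$$
such that, for radii at most $R_v$, both $\xi/y$ and $y/\xi$ have norm at most $1$ if $v$ is finite, and at most $2$ if $v$ is infinite.
\end{lemma}

\begin{proof}
Put $\xi=y(1+\eta)$. After division by $y\,\partial_YA(\zb,y)$, the equation becomes
$$
\eta=\sum c_{\mathbf a,j}(\Zb-\zb)^{\mathbf a}\eta^j,
$$
where each term has $\mathbf a\neq0$ or $j\geq2$. Let $b_v=\max(1,\max|c_{\mathbf a,j}|_v)$ at finite places and $b_v=2\max(1,\sum|c_{\mathbf a,j}|_v)$ at infinite places. Then $R_v=b_v^{-2}$ satisfies the stated estimate. The right-hand side sends series of norm at most $1/b_v$ to series of norm at most $1/b_v$, and its iterates starting from $0$ converge coefficientwise to $\eta$. So $\eta$ has norm at most $1/b_v$. For $y/\xi$ use the geometric series.
\end{proof}

\subsection{A zero estimate}
Fix $\zb\in\Qb^k$, positive weights $w_1,\ldots,w_k$, and a real $\Theta$ with $\Theta w_j\geq1$ for all $j$. The {\it order} of a non-zero series in $\Zb-\zb$ is the least value of $\sum w_ja_j$ over its monomials $(\Zb-\zb)^{\mathbf a}$. It is additive in products. For a non-zero polynomial we put
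$$
\size F=\sum_jw_j\deg_{Z_j}F+h(F)/\Theta.
$$

\begin{lemma}
\label{zero}
Let $K\geq1$, and let $F\in\Qb[\Zb]$ be non-zero with $F(\zb)=0$ and $\size F\leq K\ord F$. Then there is an irreducible $F^*$ with $F^*(\zb)=0$ such that, for every variable $Z_j$ occurring in $F^*$,
$$
\deg_{Z_j}F^*\ll1,\qquad h(F^*)\ll\Theta w_j.
$$
The constants depend only on $k$ and $K$.
\end{lemma}

\begin{proof}
We use induction on $k$; for $k=0$ there is no such $F$. Note that
\begin{equation}
\label{partial}
\sum_j\deg_{Z_j}F\leq\Theta\sum_jw_j\deg_{Z_j}F.
\end{equation}
By Gelfond's inequality, the sizes of the irreducible factors of $F$, counted with multiplicity, add up to at most $2\size F$. Their orders add up to $\ord F$. So we may assume that $F$ is irreducible with $0<\size F\leq2K\omega$, where $\omega=\ord F$. If $w_j\geq\omega/2$ for every variable occurring in $F$, then $\size F\leq4Kw_j$ for these variables, and we take $F^*=F$.

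Otherwise choose $j$ with $w_j<\omega/2$ and $e=\deg_{Z_j}F\geq1$. The resultant $R$ of $F$ and $\partial F/\partial Z_j$ with respect to $Z_j$ is non-zero. It is a determinant with $2e-1$ rows, so $h(R)\leq2e(h(F)+2\sum_i\deg_{Z_i}F)$. By~\eqref{partial},
$$
\size R\leq6e\size F\leq12Ke\omega.
$$
Now write the Sylvester matrix using powers of $Z_j-z_j$. The entries in the column of $(Z_j-z_j)^l$ have order at least $\omega-(l+1)w_j\geq\omega/2-lw_j$. As $ew_j\leq2K\omega$, this is at least $\omega/4$ for $0\leq l\leq e/(8K)$. There are at least $e/(8K)$ such columns, whence $\ord R\geq e\omega/(32K)>0$. Therefore $\size R\leq384K^2\ord R$, and the inductive hypothesis applies to $R$.
\end{proof}

\subsection{Relations}
From here to the end of Section~\ref{proofclaim}, $t$ and $g_1,\ldots,g_s$ are as in Theorem~\ref{main}, and $H\geq H_0$. We may assume $\F=\Qb(t,\gb)$. Constants depend only on $r,s,d$ and on any further parameters that are indicated. {\it We always suppose that $h(P)/H_0$ exceeds a sufficiently large constant of this kind.}

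In particular $t(P)\neq0,\infty$. Also $t(P)$ is not a root of the leading coefficient, the constant coefficient or the discriminant of $G_i$ with respect to $Y$, as these polynomials have height $O(H_0)$. So $g_i(P)$ is a finite, non-zero, simple root of $G_i(t(P),Y)$, and $g_i$ expands at $P$ as a power series in $t-t(P)$. Moreover $h(g_i(P))\ll h(P)$, and so
\begin{equation}
\label{upper}
h(u(P))\ll\|u\|h(P)\qquad(u\in U).
\end{equation}
Clearly $\deg u\ll\|u\|$. In the other direction we have:

\begin{lemma}
\label{divisors}
For $u\in U$ we have $\|u\|\ll\deg u$. If $a\in\F^*$ has degree at most $d^2$, there are an integer $1\leq q\ll1$ and $\nb\in\Z^s$ with $|\nb|\ll1$ such that $\|u^q\gb^{\nb}\|\ll\deg(au)$.
\end{lemma}

\begin{proof}
The divisors of the $g_i$ are linearly independent. So there are points $Q_1,\ldots,Q_s$ for which the matrix $(\ord_{Q_j}g_i)$ is non-singular. Its entries are integers bounded by $d$. If $u$ has exponents $\lambda_i$, then
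$$
\Big|\ord_{Q_j}a+\sum_i\lambda_i\ord_{Q_j}g_i\Big|\leq\deg(au)\qquad(j=1,\ldots,s).
$$
Multiply by the adjugate matrix, and let $q$ be the absolute value of the determinant. For $a=1$ we get $\nb=0$, which gives the first assertion.
\end{proof}

\begin{definition}
A {\rm relation} for $\gamma\in U^r$ is a polynomial $f\in\Qb[T,X_1,\ldots,X_r]$ with
$$
f(t(P),\Xb)\neq0,\qquad f(t(P),\gamma(P))=0.
$$
An {\rm$M$-transform} of $\gamma$ is a tuple $\delta=(\gamma^{\mb_i}\gb^{\nb_i})_{1\leq i\leq r}$, where $\mb_1,\ldots,\mb_r\in\Z^r$ are linearly independent, $\nb_i\in\Z^s$, and $|\mb_i|,|\nb_i|\leq M$.
\end{definition}

\begin{lemma}
\label{transform}
The following hold with constants depending also on $M$.
\begin{itemize}
\item[(i)] Let $\gb'$ consist of $q$-th roots of the $g_i$, with $q\leq M$. Let $\varphi=\Phi(t,\gb',\Xb)$, where $\Phi$ is a Laurent polynomial of height at most $H$ with exponents bounded by $M$, and let $\varphi_P$ be its specialization. If $\varphi\neq0$ and $\varphi_P=0$, then $h(P)\ll H$. If $\varphi_P\neq0$ and $\varphi_P(\gamma(P))=0$, then $\gamma$ has a relation of degree $O(1)$ and height $O(H)$.
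\item[(ii)] If $\gamma$ has a relation of degree at most $M$ and height at most $H$, then each of its $M$-transforms has a relation of degree $O(1)$ and height $O(H)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may suppose that $\Phi$ is a polynomial. By Lemma~\ref{norm}(ii) with $A_i=G_i(T,Y^q)$, there is a non-zero $f\in\Qb[T,\Xb]$ of degree $O(1)$ and height $O(H)$ such that $\varphi$ divides $f(t,\Xb)$ in $\Qb[t,\gb',\Xb]$. If $f(t(P),\Xb)=0$, then $t(P)$ is a root of a non-zero polynomial of height $O(H)$, so $h(P)\ll H$. This proves the first assertion. In the second, either $f$ is the required relation, or $h(P)\ll H$ and $\varphi_P$ itself is.

(ii) Let $q=|\det(\mb_i)|$, and let $\delta',\gb'$ consist of $q$-th roots of the $\delta_i,g_i$. Each $\gamma_j$ is a root of unity times a monomial in $\delta',\gb'$ with bounded exponents, and the matrix of the exponents of $\delta'$ is non-singular. Substituting in the given relation and using (i), we get a relation $f$ for $\delta'$. The product of the $f(T,\zeta_1X_1,\ldots,\zeta_rX_r)$ over all $q$-th roots of unity $\zeta_j$ is a polynomial in $T,X_1^q,\ldots,X_r^q$, and gives a relation for $\delta$.
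\end{proof}

\section{Proof of Theorem~\ref{main}.}
\label{strategy}

The essential point is that a polynomial relation forces an approximate multiplicative relation with bounded exponents.

\begin{theorem}
\label{relation}
If $\gamma\in U^r$ has a relation of degree at most $d$ and height at most $H$, then there are $\mb\in\Z^r\setminus\{0\}$ and $\nb\in\Z^s$ with
\begin{equation}
\label{goal}
|\mb|,|\nb|\ll1,\qquad\|\gamma^{\mb}\gb^{\nb}\|\ll H/h(P).
\end{equation}
\end{theorem}

\noindent{\bf Deduction of Theorem~\ref{main}.}\quad
We start with $k=0$ and the standard basis. Suppose that we have a basis and $\rho_1,\ldots,\rho_k$, bounded as required, which satisfy (a). Write the equations of $V$ in the coordinates $X_i'=\chi_i(\Xb)$, and substitute $X_i'=\delta_i(P)\rho_i$ for $i\leq k$. By (a) and~\eqref{upper} we have $h(\delta_i(P))\ll H$. So we obtain Laurent polynomials $\varphi$ in $X_{k+1}',\ldots,X_r'$ as in Lemma~\ref{transform}(i), with $M\ll1$ and height $O(H)$. Each $\varphi_P$ vanishes at $(\chi_i(\gamma(P)))_{i>k}$.

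If all the $\varphi_P$ are zero, then (b) holds. If moreover $h(P)/H$ is large, then all the $\varphi$ are zero by that lemma, and this is (c).

Otherwise $k<r$, and the lemma gives a relation for $(\chi_i(\gamma))_{i>k}$ of degree $O(1)$ and height $O(H)$. Theorem~\ref{relation} yields a primitive character $\chi$ in the span of $\chi_{k+1},\ldots,\chi_r$, an integer $a\geq1$ and a vector $\nb$, all bounded, with $\|\chi(\gamma)^a\gb^{\nb}\|\ll H/h(P)$. After a bounded change of $\chi_{k+1},\ldots,\chi_r$ we have $\chi=\chi_{k+1}$, and we let $\rho_{k+1}$ be an $a$-th root of $\gb^{-\nb}$. Now (a) holds with $k+1$ in place of $k$. The process stops after at most $r$ steps.\qed

\medskip
We shall prove Theorem~\ref{relation} by induction on $r$. The following statement, proved in the next section, removes a variable when all the relevant monomials have the same order of magnitude $\nu$.

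\begin{claim}
\label{claim}
Let $K\geq1$ and $\nu>0$. Let $\gamma\in U^r$ satisfy $\|\gamma\|\leq K\nu$ and have a relation $f$ of degree at most $d$ and height at most $H$. Assume one of the following, where $\mb$ runs over $\Z^r$ with $0<|\mb|\leq d$:
\begin{itemize}
\item[(I)] $f$ does not involve $T$, and $\deg\gamma^{\mb}\geq\nu/K$ for all $\mb$;
\item[(II)] $\nu=1$, and $\deg(a\gamma^{\mb})\geq1/K$ for all $\mb$ and all $a\in\F^*$ with $\deg a\leq d^2$.
\end{itemize}
Put $H'=H+\nu H_0$. Then either $\nu h(P)\ll H'$, or $r\geq2$ and some $r-1$ coordinates of $\gamma$ have a relation of degree $O(1)$ and height $O(H')$. The constants depend only on $r,s,d,K$.
\end{claim}

From now on we assume Theorem~\ref{relation}, for every $d$, when there are fewer than $r$ coordinates. For $r=1$ nothing is assumed. The next lemma shows that different orders of magnitude are already covered by this assumption.

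\begin{lemma}
\label{scales}
Let $\gamma$ be as in Theorem~\ref{relation}, and let $\theta=\|\gamma^{\mb}\gb^{\nb}\|$ with $\mb\neq0$ and $|\mb|,|\nb|\leq M$. Then, with constants depending also on $M$, either~\eqref{goal} has a solution, or $\gamma$ has an $O(1)$-transform $\delta$ with $\|\delta\|\ll\theta$. In the latter case
\begin{equation}
\label{dagger}
\|\gamma\|\ll1+\theta.
\end{equation}
\end{lemma}

\begin{proof}
We may suppose $\theta\geq H/h(P)$. Put $\delta_1=\gamma^{\mb}\gb^{\nb}$. Suppose that for some $k<r$ we have found $\delta_i=\gamma^{\mb_i}\gb^{\nb_i}$ ($i\leq k$) with bounded exponents, with independent $\mb_i$, and with $\|\delta_i\|\ll\theta$. Complete them by $r-k$ coordinates of $\gamma$ to an $O(1)$-transform. By Lemma~\ref{transform}(ii) this has a relation $f$ of degree $O(1)$ and height $O(H)$. Consider
$$
f^*=f(T,\delta_1(P),\ldots,\delta_k(P),X_{k+1},\ldots,X_r).
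$$

If $f^*$ vanishes identically at $T=t(P)$, then some coefficient of $f$ with respect to $X_{k+1},\ldots,X_r$ is a relation for $(\delta_1,\ldots,\delta_k)$. The inductive hypothesis then gives~\eqref{goal}.

If not, $f^*$ is a relation for the last $r-k$ coordinates, of height $O(\theta h(P))$ by~\eqref{upper}. The inductive hypothesis then provides $\delta_{k+1}$.

On reaching $k=r$ we have the transform. Since $\|\gamma^{\mb_i}\|\ll1+\theta$, Cramer's rule gives~\eqref{dagger}.
\end{proof}

\noindent{\bf Deduction of Theorem~\ref{relation} from Claim~\ref{claim}.}\quad
Let $f$ be the given relation. A solution of~\eqref{goal} for an $O(1)$-transform of $\gamma$ gives one for $\gamma$. So in each use of Lemma~\ref{scales} below we may suppose that the second alternative holds.

\medskip
\noindent{\it Large exponents.} We first show that
\begin{equation}
\label{notlarge}
\|\gamma\|\ll1+H/h(P).
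\end{equation}
Put $\nu=\|\gamma\|$, which we may suppose larger than a suitable constant. By~\eqref{dagger} and Lemma~\ref{divisors}, $\deg\gamma^{\mb}\gg\nu$ for $0<|\mb|\leq d$. So case (I) of the Claim applies, with $K\ll1$, to the relation $f(t(P),\Xb)$, and here $H'\ll H+h(P)+\nu H_0$. Either $\nu\ll H'/h(P)$, or the inductive hypothesis gives bounded $\mb\neq0$ and $\nb$ with $\|\gamma^{\mb}\gb^{\nb}\|\ll H'/h(P)$. Using~\eqref{dagger} again, in both cases
$$
\nu\ll1+\frac{H}{h(P)}+\nu\frac{H_0}{h(P)}.
$$
As $h(P)/H_0$ is large, \eqref{notlarge} follows.

By~\eqref{notlarge}, any bound $h(P)\ll H$ implies $\|\gamma_1\|\ll H/h(P)$ and ends the proof. In particular we may suppose $h(P)\geq H$, so that $\|\gamma\|\ll1$.

By Lemma~\ref{divisors} there is $M\ll1$ with the following property. If $\theta$ is the least value of $\|\gamma^{\mb}\gb^{\nb}\|$ with $0<|\mb|\leq M$ and $|\nb|\leq M$, then
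\begin{equation}
\label{middle}
\deg(a\gamma^{\mb})\geq\theta/M\qquad\hbox{whenever }0<|\mb|\leq d,\ a\in\F^*,\ \deg a\leq d^2.
\end{equation}
Let $\eta>0$ be a small constant. It will be fixed in the next step, where the implied constants do not depend on it.

\medskip
\noindent{\it Small exponents.} Suppose $\theta\leq\eta$. By Lemmas~\ref{scales} and~\ref{transform}(ii) there is an $O(1)$-transform $\delta$ with $\nu:=\|\delta\|\ll\eta$, having a relation $f'$ of degree at most $d'$ and height $O(H)$, where $d\leq d'\ll1$. If $\nu=0$ we are done. If $f'(T,\delta(P))\neq0$, then its root $t(P)$ satisfies $h(P)\ll H+\eta h(P)$ by~\eqref{upper}. For small $\eta$ this gives $h(P)\ll H$, and we are done again. Otherwise any non-zero coefficient of $f'$ with respect to $T$ is a relation for $\delta$ not involving $T$.

Let $0<|\mb|\leq d'$. Lemma~\ref{scales}, applied to $\delta$, gives an $O(1)$-transform $(\delta^{\mb_i}\gb^{\nb_i})_i$ of norm $O(\|\delta^{\mb}\|)$. Then $|\nb_i|\ll\eta$, so $\nb_i=0$ if $\eta$ is small. Hence $\nu\ll\|\delta^{\mb}\|\ll\deg\delta^{\mb}$. We now fix $\eta$ so small that all this holds and $\nu\leq1$.

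Case (I) of the Claim applies to $\delta$, with $H'\ll H$. Its first alternative gives~\eqref{goal} directly, and its second does so by the inductive hypothesis.

\medskip
\noindent{\it Intermediate exponents.} Suppose $\theta>\eta$. By~\eqref{middle} and $\|\gamma\|\ll1$, case (II) of the Claim applies to $\gamma$ with $K\ll1$ and $H'\leq2H$. Either $h(P)\ll H$, or the inductive hypothesis gives~\eqref{goal}.\qed

\section{Proof of Claim~\ref{claim}}
\label{proofclaim}

Put
$$
\Theta=H'/\nu=H/\nu+H_0\geq1+1/\nu.
$$
We may suppose that $h(P)/\Theta$ exceeds a large constant, since otherwise the first alternative of the Claim holds.

Write $\xb=\gamma(P)$. We replace $f$ by a suitable partial derivative with respect to $\Xb$, of order one less than the multiplicity of $f(t(P),\Xb)$ at $\xb$. After renumbering, $f$ is then a relation of height $O(H)$ with $\partial f/\partial X_r\neq0$ at $(t(P),\xb)$. Put
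$$
\Zb=(T,X_1,\ldots,X_{r-1}),\qquad\zb=(t(P),x_1,\ldots,x_{r-1}),\qquad\Ri=\Qb[[\Zb-\zb]].
$$
We give weight $1$ to $T$ and weight $\nu$ to $X_1,\ldots,X_{r-1}$. We identify $t$ with $T$ and each $g_i$ with its expansion at $P$, so that $\F$ lies in the fraction field of $\Ri$. Let $\xi_j=X_j$ for $j<r$, and let $\xi_r\in\Ri$ be the solution of $f(\Zb,\xi_r)=0$ with constant term $x_r$.

Choose $q\geq1$ such that $\gamma_j^q=\gb^{\nb_j}$ with $\nb_j\in\Z^s$ for all $j$; then $|\nb_j|\leq Kq\nu$. We have no bound for $q$, and no constant will depend on it. The series
$$
\phi_j=\xi_j^q\,\gb^{-\nb_j}\qquad(j=1,\ldots,r)
$$
have constant term $1$. They lie in the field ${\mathbb L}=\F(\xi_1,\ldots,\xi_r)$, which has transcendence degree $r$ over $\Qb$.

\begin{lemma}
\label{degree}
The $\phi_j$ are algebraically independent, and the degree $E=[{\mathbb L}:\Qb(\phi_1,\ldots,\phi_r)]$ is at least $q^r\nu/K$.
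\end{lemma}

\begin{proof}
Let $\tilde f=\sum a_{\mb}\Xb^{\mb}$, summed over non-zero terms, be the irreducible factor of $f(t,\Xb)$ in $\F[\Xb]$ which vanishes at $(\xi_1,\ldots,\xi_r)$. It has at least two terms. By Gauss's Lemma the ratios of its coefficients have degree at most $d^2$, and in case (I) they are constant. So in both cases the functions $b_{\mb}=a_{\mb}\gamma^{\mb}$ satisfy
\begin{equation}
\label{ratio}
\deg(b_{\mb}/b_{\mb'})\geq\nu/K\qquad(\mb\neq\mb').
\end{equation}

Let $\Cu^\circ\subset\Cu$ be a non-empty affine open set on which all $g_i$ and $a_{\mb}$ are invertible. The equation $\tilde f=0$ defines an integral hypersurface $W\subset\Cu^\circ\times\Gm^r$ with function field ${\mathbb L}$, and $\phi=(\phi_j)$ is a morphism $W\to\Gm^r$. The normalization $\Cu'$ of $\Cu^\circ$ in $\F(\gamma)$ is finite and \'etale over $\Cu^\circ$, of degree $e$ say. So $W'=W\times_{\Cu^\circ}\Cu'$ is reduced. Define $\psi\colon W'\to\Gm^r$ by $\psi(Q,\Xb)=\Xb/\gamma(Q)$.

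The fibre of $\psi$ over $\yb$ is the scheme of zeros on $\Cu'$ of $\sum\yb^{\mb}b_{\mb}$. Let $\yb$ be general. Then the fibre is reduced, as we are in characteristic zero. Also there is no cancellation in this sum at any of the finitely many points $Q$ at infinity of $\Cu'$. So the fibre is finite, and by~\eqref{ratio} its cardinality is
$$
-\sum_Q\min_{\mb}\ord_Qb_{\mb}\geq e\nu/K.
$$
The composite of $W'\to W$ with $\phi$ is $\psi$ followed by the $q$-th power map, which has degree $q^r$. Hence a general fibre of $\phi$ is finite with at least $q^r\nu/K$ points. The lemma follows.
\end{proof}

\noindent{\bf The auxiliary functions.}\quad
Choose a basis $\mu_1,\ldots,\mu_E$ of ${\mathbb L}$ over $\Qb(\phi)$ consisting of monomials in $T$, the $g_i$ and the $\xi_j$, with non-negative exponents. Fix a number field containing $t(P)$, $\gb(P)$, $\xb$ and the coefficients of $f$ and of the $G_i$. Let $L$ be an integer which is sufficiently large in terms of all these data, and put
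$$
D=Lq\nu.
$$
Any quantity which is independent of $L$, or grows only logarithmically with $L$, is then smaller than both $D$ and $D/\nu$. The parameter $L$ will not occur in the conclusion.

Let $J$ be a positive integer, to be chosen shortly, and let $N=\lfloor D/J\rfloor$. We look for algebraic numbers $\beta_{j,i,\mathbf l}$, not all zero, such that
\begin{equation}
\label{aux}
\sum_{j=0}^{J-1}\Psi_jT^{jN}=0,\qquad\hbox{where}\quad
\Psi_j=\sum_{i=1}^E\ \sum_{0\leq l_1,\ldots,l_r<L}\beta_{j,i,\mathbf l}\,\mu_i\phi^{\mathbf l}.
\end{equation}
Multiply by $G=(g_1\cdots g_s)^{\lceil rKD\rceil}$. Each term becomes a monomial with non-negative exponents, which are $O(D)$ in $T,g_1,\ldots,g_s$ and $O(D/\nu)$ in $\xi_1,\ldots,\xi_r$, uniformly in $J$.

We apply Lemma~\ref{norm} to $g_1,\ldots,g_s,\xi_r$, with the polynomials $G_1,\ldots,G_s,f$. The $G_i$ do not involve $\Xb$, and $f$ can involve $T$ only if $\nu=1$. So the degree $N_j'$ of that lemma is $O(D)$ for the variable $T$ and $O(D/\nu)$ for the others. Also $S\ll DH_0+DH/\nu=\Theta D$. Thus~\eqref{aux} is implied by a linear system of height $O(\Theta D)$ with
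$$
O\big(D(D/\nu)^{r-1}\big)=O(L^rq^r\nu)
$$
equations. By Lemma~\ref{degree} there are $JEL^r\geq JL^rq^r\nu/K$ unknowns. We can therefore fix $J\ll1$ so that there are at least twice as many unknowns as equations. Siegel's Lemma gives a non-zero solution with
\begin{equation}
\label{hbeta}
h(\beta)\ll\Theta D.
\end{equation}
The $\mu_i\phi^{\mathbf l}$ are linearly independent over $\Qb$, so the $\Psi_j$ are not all zero.

\medskip
\noindent{\bf A lower bound for the order.}\quad
Let $\omega$ be the least order of the non-zero $\Psi_j$. Choose a monomial $(\Zb-\zb)^{\mathbf a}$ of weight $\omega$ whose coefficients $c_j$ in the $\Psi_j$ are not all zero. By the minimality of $\omega$, equation~\eqref{aux} gives $\sum c_jt(P)^{jN}=0$. So $t(P)^N$ is a root of a non-zero polynomial, and
\begin{equation}
\label{lower}
Nh(P)\leq h(c_0:\cdots:c_{J-1})+\log2.
\end{equation}

To estimate the right-hand side, we apply Lemma~\ref{eisenstein} to each of the series $T,g_1,\ldots,g_s,\xi_1,\ldots,\xi_r$, using only the variables which occur in its equation. For $T$ and the $g_i$, the sum $\sum_v\log(1/R_v)$ is $O(h(P))$. For the $\xi_j$ it is $O(\nu h(P))$. This follows from~\eqref{upper} and $1\leq H\leq\nu h(P)$, and again from the fact that $f$ involves $T$ only if $\nu=1$. Taking minima, we get radii $R_v'$ for $T$ and $R_v''$ for $X_1,\ldots,X_{r-1}$ which serve for all these series, with
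$$
\sum_v\log(1/R_v')\ll h(P),\qquad\sum_v\log(1/R_v'')\ll\nu h(P).
$$

As $\phi^{\mathbf l}$ has constant term $1$, it is a product of $O(D+D/\nu)$ factors $(g_i/g_i(P))^{\pm1}$ and $\xi_j/x_j$. So its norm is at most $1$ at finite places, and at most $\exp(O(\Theta D))$ at infinite places. The norms of the $\mu_i$ are independent of $L$ and at most $1$ at almost all places. The number of terms in $\Psi_j$ is polynomial in $L$. Finally, with $\mathbf a=(a_0,\ldots,a_{r-1})$, the number $|c_j|_v$ is at most the norm of $\Psi_j$ divided by $(R_v')^{a_0}(R_v'')^{a_1+\cdots+a_{r-1}}$. We take logarithms, sum over $v$, and use~\eqref{hbeta} and $a_0+\nu(a_1+\cdots+a_{r-1})=\omega$. This gives
$$
h(c_0:\cdots:c_{J-1})\ll\Theta D+\omega h(P).
$$
Since $N\gg D$ and $h(P)/\Theta$ is large, comparison with~\eqref{lower} yields
\begin{equation}
\label{order}
\omega\gg D.
\end{equation}

\medskip
\noindent{\bf Conclusion.}\quad
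Choose $j$ with $\Psi_j\neq0$. By Lemma~\ref{norm}(ii) and~\eqref{hbeta}, the series $G\Psi_j$ divides in $\Ri$ a non-zero $F\in\Qb[\Zb]$ of height $O(\Theta D)$, whose degree is $O(D)$ in $T$ and $O(D/\nu)$ in the other variables. Hence $\size F\ll D\ll\ord F$ by~\eqref{order}. Lemma~\ref{zero} gives an irreducible $F^*$ of degree $O(1)$ which vanishes at $\zb$.

If $F^*$ involved only $T$, it would be a constant multiple of $T-t(P)$ of height $O(\Theta)$. This is impossible because $h(P)/\Theta$ is large. So $r\geq2$ and $F^*$ involves some $X_j$, whence $h(F^*)\ll\Theta\nu=H'$. Being irreducible, $F^*$ is not divisible by $T-t(P)$. Thus it is a relation for $(\gamma_1,\ldots,\gamma_{r-1})$. This proves the Claim, and with it Theorems~\ref{relation} and~\ref{main}.\qed

\section{Proofs of Theorems~\ref{specialization} and~\ref{powersums}}
\label{coro}

In this section the constants may depend on the fixed data of each statement, and $h(P)$ is large in terms of these data.

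\medskip
\noindent{\bf Proof of Theorem~\ref{specialization}.}\quad
If~\eqref{structure} holds, then $\gamma\,\delta(P)/\delta$ lies in $V$ and specializes to $\gamma(P)$. We prove the converse.

Since $\F^*/\Qb^*$ is torsion-free, there are $g_1,\ldots,g_s$, independent modulo constants, such that every coordinate of an element of $\Gamma_0$ is a constant times a monomial in $\gb$. We may arrange that $\F=\Qb(t,\gb)$, by adjoining to the list $w-a$, where $w$ is a non-constant generator of $\F$ over $\Qb(t)$ and $a$ is a general constant. After clearing denominators, $V$ has equations as in Theorem~\ref{main}.

Each $\gamma\in\Gamma$ can be written as $\kappa u$ with $\kappa\in\Gm^r(\Qb)$ and $u\in U^r$. The exponent vector of $u$ defines a $\Q$-linear map from $\Gamma$ modulo torsion to $\Q^{rs}$. It is injective because $\Gamma_0$ is constant-free. Together with Lemma~\ref{divisors} this gives
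\begin{equation}
\label{norms}
h(\kappa)\ll\|u\|\ll\deg\gamma\ll\|u\|.
\end{equation}
By~\eqref{upper} and~\eqref{norms}, the last inequality of~\eqref{structure} follows from the previous one after enlarging $C$.

We use induction on $r$. The case $r=0$ says only that a non-zero element of $\F$ has finitely many zeros. For $r\geq1$, apply Theorem~\ref{main} to $u$ and $\kappa^{-1}V$, with $H\ll1+\|u\|$. There are only finitely many possibilities for the $\chi_i$ and $\rho_i$.

Suppose first that $k<r$, and let $\pi=(\chi_1,\ldots,\chi_k)$. Write the equations of $V$ as Laurent polynomials in $\chi_{k+1},\ldots,\chi_r$. Their coefficients define $V'\subseteq\Gm^k$ with $\pi^{-1}V'\subseteq V$, and (b) says that $\pi\gamma(P)\in V_P'$. The group $\pi\Gamma_0$ is constant-free, with division group $\pi\Gamma$. So the inductive hypothesis gives $\rho',B',\delta'$ for $\pi\gamma$ and $V'$. Put $B=\pi^{-1}B'$, and let $\rho\in\Gamma$ be a fixed lift of $\rho'$. Using a fixed linear section of $\Gamma\to\pi\Gamma$ modulo torsion, and correcting by a torsion point, we lift $\delta'$ to $\delta\in\Gamma$ with $\deg\delta\ll\deg\delta'$. Then~\eqref{structure} holds.

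Suppose now that $k=r$, and define $u_0\in U^r$ by $\chi_i(u_0)=\rho_i$. By (a),
$$
\|u/u_0\|\ll(1+\|u\|)/h(P).
$$
Hence $\|u\|\ll1$, $H\ll1$ and $\|u/u_0\|\ll1/h(P)$. So (c) applies, and shows that $\gamma(P)\,u_0/u_0(P)\in V$. The exponent vector of $u_0$ belongs to a fixed finite set, and lies within $O(1/h(P))$ of the image of $\Gamma$ in $\Q^{rs}$, a fixed linear subspace. Therefore it lies in that subspace. Thus $u_0$ is a constant multiple of some $\rho\in\Gamma$, chosen once for each $u_0$. Now~\eqref{structure} holds with $\delta=\gamma/\rho$ and $B$ trivial.\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{bounds}.}\quad
Since $\gamma\,\delta(P)/\delta\in V$, we have $\dist(\gamma,V)\leq\deg\delta\leq C/h(P)$. This is the first bound.

For the second, fix a quotient map $\pi\colon\Gm^r\to\Gm^k$ with kernel $B$. Then $\pi\delta=\pi(\gamma/\rho)$. So there is a positive integer $N'\ll N$ such that $(\pi\delta)^{N'}$ is defined over $\F$, and $N'\deg(\pi\delta)$ is an integer. If $h(P)/N$ is large, this integer is zero. Then $\pi\delta$ is constant, equal to $\pi\delta(P)$, and so $\gamma\in\delta(P)\rho B\subseteq V$, a contradiction.\qed

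\medskip
\noindent{\bf Proof of Theorem~\ref{powersums}.}\quad
For the moment let $\lambda$ be any rational number, and suppose that~\eqref{sum} holds without proper vanishing subsums. Choose $\gb$ as above so that $f_i/f_r$ is a constant times $\gb^{\mathbf e_i}$ for $i<r$. By assumption $\mathbf e=(\mathbf e_1,\ldots,\mathbf e_{r-1})\neq0$. Let $\gamma\in U^{r-1}$ have exponent vector $\lambda\mathbf e$. After division by $f_r(P)^\lambda$, equation~\eqref{sum} says that $\gamma(P)$ lies on an affine hyperplane with constant coefficients. We apply Theorem~\ref{main} to it, with $H\ll1+h(\alpha)+|\lambda|$.

If this hyperplane contained a coset of positive dimension through $\gamma(P)$, then grouping the terms by their characters on the subtorus would give a proper vanishing subsum. So the coset in (b) is a point. By (a), there is $u_0$ in a fixed finite subset of $U^{r-1}$ with $\|\gamma/u_0\|\ll H/h(P)$. Let $C_1$ be a large constant.

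If $h(P)\leq C_1H$, then $|\lambda|\ll\|\gamma\|\ll H/h(P)$. As $h(P)$ is large, this gives $|\lambda|h(P)\ll1+h(\alpha)$.

If $h(P)>C_1H$, then the exponent vector of $u_0$ is so close to the line $\Q\mathbf e$ that it lies on it. So it equals $\lambda_0\mathbf e$, with $\lambda_0$ in a fixed finite set, and $|\lambda-\lambda_0|\ll H/h(P)$. In particular $|\lambda|\ll1$, and therefore
\begin{equation}
\label{near}
|\lambda-\lambda_0|h(P)\ll1+h(\alpha).
\end{equation}
By (c), the $f_i^{\lambda_0}$ satisfy a linear relation over $\Qb$ whose terms specialize at $P$ to those of~\eqref{sum}. This relation has no proper vanishing subsums, so $\lambda_0\in\Lambda$.

Since $0\in\Lambda$, in both cases $\dist(\lambda,\Lambda)h(P)\ll1+h(\alpha)$, which is the required bound.

Finally let $\lambda\in\Lambda$. Take for $\alpha$ the coefficients of a corresponding identity, and let $h(P)$ tend to infinity. We are eventually in the second case, and~\eqref{near} shows that $\lambda$ is one of the finitely many $\lambda_0$. So $\Lambda$ is finite.\qed

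\end{document}
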